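\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\Vect}{\mathsf{Vec}}
\newcommand{\sVec}{\mathsf{sVec}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\gau}{/\!\!/}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
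\newtheorem{definition}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Conformal nets from modular tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every unitary modular tensor category is the category of dualizable representations of a conformal net, and is the Drinfel'd center of an increasing union of unitary fusion categories, in both cases up to a possible tensor factor $\sVec$. That factor can be avoided whenever the invertible objects span a non-degenerate subcategory. Conformal nets are meant in the coordinate free sense of Bartels, Douglas and Henriques. Our nets have infinite index in general, and positivity of the energy is not required.
\end{abstract}

\tableofcontents

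\section{Introduction and statement of results}

Henriques \cite{Hen17} showed that the representation category of a finite index conformal net $\cA$ is the Drinfel'd center of its category of solitons:
\[
Z(T_\cA)\cong\Rep(\cA).
\]
This provides a candidate for the value on a point of a Reshetikhin--Turaev theory, provided that its modular tensor category comes from a conformal net. Two questions remain. Which unitary modular tensor categories come from conformal nets? And which ones are Drinfel'd centers?

We show that if one counts the dualizable objects then, up to one fermion, the answer to both questions is: all of them. Given a unitary modular tensor category $\cB$, we construct a rigid semisimple tensor category $\cC$ and a conformal net $\cA$ such that
\[
\Rep^{\mathrm d}(\cA)\;\cong\;Z(\cC)\;\cong\;\cB\quad\text{or}\quad\cB\boxtimes\sVec .
\]
Here $\Rep^{\mathrm d}$ denotes the category of dualizable representations. The only input of the construction is $\cB$.

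\subsection{Motivations and earlier work}

The first question is the \emph{reconstruction problem} (see \cite{Kaw15}). It is closely related to Jones' question of whether all subfactors come from conformal field theory. In its classical form it asks for a chiral net of finite index, and it has been answered one family at a time. Beyond loop groups and lattices, the known cases include the doubles of subfactors of index less than four \cite{Bis16}, twisted doubles of finite groups \cite{EG22}, and recently the double of the Haagerup subfactor \cite{Hua26,DJX26}. Every simple unitary strongly rational vertex operator algebra is now known to give such a net \cite{OAI26}, but one must first find the vertex algebra. Jones tried to build a net directly from the category, as a limit of spin chains. This produced representations of Thompson's groups which do not extend continuously to the rotations \cite{Jon18}.

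For the second question, $\cB$ is the center of a \emph{fusion} category if and only if its Witt class vanishes \cite{DMNO13}. The known ways around this obstruction change the kind of object whose center is taken. Henriques uses a non-rigid category of solitons, which presupposes a net. Kong and Zheng \cite{KZ18} enrich over $\cB$ itself. Freed, Scheimbauer and Teleman \cite{FST26} adjoin new objects to the $3$-category of fusion categories. We will see that ordinary rigid semisimple tensor categories suffice, once they are allowed infinitely many simple objects.

\subsection{Representations and centers}

A \emph{conformal net} always means an irreducible conformal net in the sense of \cite{BDH15,Hen17}; the definition is recalled in Section~\ref{sec:def}. Such a net is diffeomorphism covariant, strongly additive, split and Haag dual. We write $\Rep(\cA)$ for its braided tensor category of representations on separable Hilbert spaces.

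A \emph{unitary tensor category} is a rigid $C^*$-tensor category with simple unit. We call it \emph{locally finite} if it is the union of a sequence $\cC_1\subset\cC_2\subset\cdots$ of full fusion subcategories. Its completion under countable direct sums is denoted $\Hilb(\cC)$. Drinfel'd centers are formed with unitary half-braidings, so $Z(\cC)$ is a full subcategory of $Z(\Hilb(\cC))$.

We write $\cB_\pt$ for the subcategory of $\cB$ spanned by the invertible objects, and $\sVec$ for the braided category of super vector spaces.

\subsection{Main results}

\begin{maintheorem}\label{thmA}
Let $\cB$ be a unitary modular tensor category. Then there is a conformal net $\cA$ and a braided equivalence
\[
\Rep^{\mathrm d}(\cA)\cong\cB\boxtimes\cS,\qquad \cS\in\{\Vect,\sVec\}.
\]
One can achieve $\cS=\Vect$ if $\cB_\pt$ is non-degenerate, or more generally if $\cB$ is Witt equivalent to a unitary modular tensor category with that property.
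\end{maintheorem}

In particular, every unitary modular tensor category without non-trivial invertible objects is realized exactly. Theorem~\ref{thmA} follows from the next two results.

\begin{maintheorem}\label{thmB}
Let $\cB$ be a unitary modular tensor category. Then there is a locally finite unitary tensor category $\cC$ with $Z(\cC)\cong\cB\boxtimes\cS$, where $\cS$ is as in Theorem~\ref{thmA}.
\end{maintheorem}

For example, the Fibonacci category, and the Chern--Simons categories $SU(N)_k$ with $N$ and $k$ coprime, are Drinfel'd centers of rigid semisimple categories.

\begin{maintheorem}\label{thmC}
Let $\cC$ be a locally finite unitary tensor category. Then there is a conformal net $\cA$ and a unitary braided equivalence $\Rep(\cA)\cong Z(\Hilb(\cC))$.
\end{maintheorem}

\begin{remark}
Theorem~\ref{thmA} does not settle the classical form of the reconstruction problem. We do not claim that $\cA$ has positive energy. Moreover, $\cA$ has infinite index when $\cC$ is infinite. Indeed, every $y\in\cC$ is contained in the central object $\bigoplus_x x\ot y\ot\bar x$ \cite{NY16}, so $\Rep(\cA)$ is not the completion of a fusion category. We also do not know whether the factor $\sVec$ can always be removed.
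\end{remark}

Here is the idea of the proofs. The center of a fusion category can contain $\cB$ only together with a complementary factor $\cD$ in the opposite Witt class. That factor cannot be removed. However, we can hide it among many copies of $\cD$ and $\cD^\rev$, and then gauge the permutations of the copies. Its non-invertible simple objects then have large dimension, and after infinitely many steps none of them is left.

For Theorem~\ref{thmC}, we attach a pair of dual objects to every gap of a random Cantor set. This gives a diffeomorphism covariant system of type I algebras. As the dimension of the Cantor set tends to one, the system acquires almost invariant, reflection positive states. The net is an infinite tensor product of such systems, twisted by half-braidings.

\section{Modular tensor categories}

In this section we prove Theorem~\ref{thmB}. All modular tensor categories are unitary.

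\subsection{Condensation}

Let $A$ be a connected \'etale algebra in a modular tensor category $\cM$. We write $\cM_A$ for its fusion category of modules and $\cM_A^0$ for the subcategory of local modules. We write $\cM\succ\mathcal N$ if $\mathcal N\cong\cM_A^0$ for some $A$. The following facts are in \cite[\S\S3--5]{DMNO13}.
\begin{enumerate}[(a)]
\item The category $\cM_A^0$ is modular. Its connected \'etale algebras are those of $\cM$ that contain $A$, and the local modules are the same in both categories. In particular, $\succ$ is transitive.
\item If $\cM\succ\mathcal N$, the two categories are Witt equivalent. Witt classes form a group, in which the inverse of $\cM$ is $\cM^\rev$. The class of $\cM$ is trivial if and only if $\cM\succ\Vect$.
\item If $\cM_A^0=\Vect$, the free module functor induces an equivalence $\cM\cong Z(\cM_A)$.
\end{enumerate}
A connected \'etale algebra is isomorphic to a $Q$-system \cite{CGGH23}, and a tensor equivalence between unitary fusion categories is isomorphic to a unitary one \cite{Reu23}. All these categories and equivalences can therefore be taken unitary.

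An invertible object is a \emph{boson} if its self-braiding is $1$, and a \emph{fermion} if it has order two and self-braiding $-1$. The sum of the distinct powers of a boson is a connected \'etale algebra.

\subsection{Gauging}

Let $G$ be a finite group with a homomorphism to $\Aut^{\mathrm{br}}(\cE)$, the group of isomorphism classes of braided autoequivalences of a modular tensor category $\cE$. There are two successive obstructions to the existence of a compatible braided $G$-crossed extension $\bigoplus_{g\in G}\cE_g$ of $\cE$. They lie in $H^3(G,\mathrm{Inv}(\cE))$ and $H^4(G,\mathbb Q/\Z)$, where $\mathrm{Inv}(\cE)$ is the group of invertible objects, and they are natural in $G$ \cite{ENO10}. If they vanish, the equivariantization $\cE\gau G$ of such an extension is a unitary modular tensor category \cite{CGPW16}. It contains $\Rep(G)$, and the local modules over the algebra $\mathrm{Fun}(G)$ give back $\cE$.

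A simple object of $\cE\gau G$ consists of the orbit of a simple object $x\in\cE_g$, together with an irreducible projective representation $\pi$ of the stabilizer $G_x$ with prescribed cocycle. Its dimension is
\begin{equation}\label{eq:dim}
[G:G_x]\cdot\dim\pi\cdot d_x
\end{equation}
\cite{BN13}. Note that $G_x$ centralizes $g$.

For permutation actions, the obstructions vanish by a theorem of Gannon and Jones \cite{GJ19}. We need other actions as well, so we use the familiar device of enlarging the group.

\begin{lemma}\label{lem:gauge}
Let $G\neq1$ be a finite perfect group with a homomorphism to $\Aut^{\mathrm{br}}(\cE)$, and let $N\ge1$. Assume that no finite subgroup of $PGL_r(\C)$, $r\le N$, maps onto a non-trivial quotient of $G$. Then there is a finite group $\Gamma$ mapping onto $G$, and a gauging $\cE\gau\Gamma$, with the following property. Forgetting the equivariant structure injects the simple objects of $\cE\gau\Gamma$ of dimension at most $N$ into the $G$-fixed simple objects of $\cE$.
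\end{lemma}

\begin{proof}
Write $G$ as a quotient of a free profinite group. Such a group has no cohomology in degrees $\ge2$ with torsion coefficients. So every class of that kind on $G$ vanishes on some finite group mapping onto $G$. Applying this to the two obstructions in turn, we get a finite group $G_1\to G$ for which a crossed extension exists. By restricting the extension, we may assume that no proper subgroup of $G_1$ maps onto $G$. Every non-trivial quotient of $G_1$ then maps onto a non-trivial quotient of $G$. Hence $G_1$ is perfect, and has no non-trivial homomorphism to $PGL_r(\C)$ for $r\le N$.

Let $\ell$ be a prime not dividing $|G_1|$, let $V\subset\mathbb F_\ell[G_1]$ be the augmentation ideal, and set $\Gamma:=V\rtimes G_1$. The module $V$ is faithful and has neither invariants nor coinvariants. So $\Gamma$ has trivial center and is the normal closure of $G_1$. It follows that $\Gamma$ is perfect and has no non-trivial homomorphism to $PGL_r(\C)$ for $r\le N$. In particular, it has no proper subgroup of index at most $N$.

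Pull back the extension to $\Gamma$, and suppose that \eqref{eq:dim} is at most $N$. Then $\Gamma_x=\Gamma$, so $g$ is central, so $g=1$. Also $\dim\pi=1$. Finally, $\pi$ is unique because $\Gamma$ is perfect.
\end{proof}

\begin{lemma}\label{lem:start}
Every modular tensor category $\cM$ is Witt equivalent to one, $\cD$, such that $\cD_\pt$ is $\Vect$ or $\sVec$. If $\cM_\pt$ is non-degenerate, one can take $\cD_\pt=\Vect$.
\end{lemma}

\begin{proof}
First let $\cM$ be pointed. It is given by a finite abelian group $P$ with a quadratic form $q:P\to\mathbb Q/\Z$ whose bilinear form $b$ is non-degenerate. Pick $m\ge2$ with $mP=0$ and $mq=0$, and identify $\frac1m\Z/\Z$ with $\Z/m$. Let $U:=(\Z/m)^2$ with the form $(s,t)\mapsto st$. Then $P':=P\oplus U^3$ defines a pointed category $\cE$ that is Witt equivalent to $\cM$, and $\Aut^{\mathrm{br}}(\cE)=O(P')$.

The perfect group $SL_3(\Z/m)$ acts orthogonally on $U^3$ without non-zero fixed vectors. Its normal closure $G\subset O(P')$ is perfect. The subgroup fixed by $G$ lies in $P$ and is $O(P')$-invariant. For $a\in P$, the map
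\[
(x,s,t)\mapsto\big(x+ta,\;s-b(x,a)-t\,q(a),\;t\big)
\]
is an isometry of $P\oplus U$, and it moves $x\in P$ out of $P$ unless $b(x,a)=0$. So $G$ has no non-zero fixed vector. Lemma~\ref{lem:gauge} with $N=1$ gives a category $\cE\gau\Gamma$ without non-trivial invertible objects.

Now let $\cM$ be arbitrary, let $(P,q)$ be its group of invertible objects, and let $R$ be the radical of $b$. Suppose that $P=P_0\oplus R$. Then $P_0$ spans a modular subcategory, which splits off as a tensor factor \cite{Mug03}. The other factor has $R$ as its group of invertible objects. By the pointed case, $\cM$ is Witt equivalent to a category whose group of invertible objects is $(R,q)$. This proves the second statement.

For the first, condense bosons until none is left, so that $q(a)\neq0$ for $a\ne0$. Then $q|_R$ is an injective homomorphism to $\frac12\Z/\Z$. So either $R=0$, or $R=\{0,f\}$ with $f$ a fermion. If $f=2a$, then $q(f)=4q(a)=b(f,a)=0$, a contradiction. So $R$ is a direct summand of $P$, and the previous paragraph applies.
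\end{proof}

\begin{proposition}\label{prop:step}
Let $\cD$ be a modular tensor category with $\cD_\pt\in\{\Vect,\sVec\}$, and let $N\ge1$. Then there is $\cD'\succ\cD$ such that every simple object of $\cD'$ of dimension at most $N$ is invertible, and $\cD'_\pt$ is equivalent to $\Vect$ or to $\cD_\pt$.
\end{proposition}

\begin{proof}
Let $k$ be large and even. The product $G:=A_{k+1}\times A_k$ of alternating groups acts by permutations on
\[
\cE:=\cD^{\boxtimes(k+1)}\boxtimes(\cD^\rev)^{\boxtimes k}=\cD\boxtimes\mathcal W,
\qquad \mathcal W:=(\cD\boxtimes\cD^\rev)^{\boxtimes k}.
\]
By Jordan's theorem on finite linear groups, Lemma~\ref{lem:gauge} applies with the bound $2N$. Let $\cM:=\cE\gau\Gamma$. The $G$-fixed simple objects of $\cE$ are the $x^{\boxtimes(k+1)}\boxtimes y^{\boxtimes k}$. A non-invertible simple object has dimension at least $\sqrt2$, so such a product has dimension at most $2N$ only if $x$ and $y$ are invertible. Hence the simple objects of $\cM$ of dimension at most $2N$ are invertible. Since $\mathcal W$ is Witt trivial, $\cM\succ\cE\succ\cD$. If $\cD_\pt=\Vect$, we take $\cD':=\cM$.

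Otherwise, let $f\in\cD$ be the fermion. The $G$-fixed invertible objects of $\cE$ are the unit, the boson $b:=1\boxtimes f^{\boxtimes k}\in\mathcal W$, and two fermions. The invertible objects of $\cM$ map injectively to this group, preserving self-braidings. If $b$ is not in the image, we again take $\cD':=\cM$.

If $b$ lifts to $\tilde b\in\cM$, let $\cD':=\cM^0_{1\oplus\tilde b}$. Applying (a) to the \'etale algebra $\mathrm{Fun}(\Gamma)\ot(1\oplus\tilde b)$, and then (b), we get
\[
\cD'\succ\cE^0_{1\oplus b}=\cD\boxtimes\mathcal W^0_{1\oplus b}\succ\cD .
\]
A simple object of $\cD'$ is a summand of the free module on a simple object $y\in\cM$, and has dimension $d_y$ or $d_y/2$. If this is at most $N$, then $y$ is invertible. So the only such objects of $\cD'$ are the unit and at most one fermion.
\end{proof}

\subsection{The Drinfel'd center}

\begin{proof}[Proof of Theorem~\ref{thmB}]
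By Lemma~\ref{lem:start}, there is $\cD_1$ Witt equivalent to $\cB^\rev$ with $(\cD_1)_\pt\in\{\Vect,\sVec\}$. Under the additional hypothesis of Theorem~\ref{thmA}, we can take $(\cD_1)_\pt=\Vect$. Proposition~\ref{prop:step} gives $\cD_{n+1}\succ\cD_n$ such that all simple objects of $\cD_n$ of dimension at most $n$ lie in $\cS_n:=(\cD_n)_\pt$, and $\cS_n$ is $\Vect$ or $\cS_1$.

Let $\cM_n:=\cB\boxtimes\cD_n$. Then $\cM_n=(\cM_{n+1})^0_{A_n}$ for some $A_n\in\cD_{n+1}$. By (b), $\cM_1$ has a connected \'etale algebra $L$ whose category of local modules is trivial. By (a), we may regard $L$ as such an algebra in every $\cM_n$. Set $\cC_n:=(\cM_n)_L$, so that $Z(\cC_n)\cong\cM_n$. Then $\cC_n$ is the full fusion subcategory of $\cC_{n+1}$ formed by the $L$-modules that are local over $A_n$. Let $\cC:=\bigcup_n\cC_n$.

For $b\in\cB$, the free module $b\ot L$ does not depend on $n$, and its half-braiding with $\cC_{n+1}$ extends its half-braiding with $\cC_n$. This gives a fully faithful braided tensor functor $\cB\to Z(\cC)$.

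An object $z\in Z(\cC)$ restricts to an object $z_n\in Z(\cC_n)$ for all large $n$. The dimension of $z_n$ does not depend on $n$, so $z_n\in\cB\boxtimes\cS_n$ for large $n$. Moreover, $\Hom(z,z')$ is the intersection of the decreasing sequence of finite dimensional spaces $\Hom(z_n,z_n')$, so it is equal to them for large $n$. Any finite set of distinct simple objects of $Z(\cC)$ therefore restricts to distinct simple objects of $\cB\boxtimes\cS_n$ for large $n$.

The ranks of the categories $\cB\boxtimes\cS_n$ are bounded. Hence the semisimple category $Z(\cC)$ has finitely many simple objects, and for large $n$ restriction is a fully faithful braided tensor functor $Z(\cC)\to\cB\boxtimes\cS_n$. Its image is a tensor subcategory containing $\cB$, so it is $\cB$ or $\cB\boxtimes\cS_n$.
\end{proof}

\section{Conformal nets}

In this section we construct the conformal net of Theorem~\ref{thmC}.

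\subsection{Coordinate free conformal nets}\label{sec:def}

An \emph{interval} is a compact subinterval of $\R$ with non-empty interior. Every oriented manifold diffeomorphic to $[0,1]$ is isomorphic to one of these, so it suffices to define nets on them.

\begin{definition}[\cite{BDH15}]
A conformal net is a functor $\cA$ from intervals and smooth embeddings to factors. It sends increasing embeddings to normal injective homomorphisms, and decreasing embeddings to normal injective anti-homomorphisms. It is continuous from the $C^\infty$ topology to the topology of pointwise norm convergence on preduals. Moreover:
\begin{enumerate}[\it i.]
\item (Locality) If $I,J\subset K$ have disjoint interiors, then $\cA(I)$ and $\cA(J)$ commute.
\item (Strong additivity) If $K=I\cup J$, then $\cA(I)$ and $\cA(J)$ generate $\cA(K)$.
\item (Split property) If $I,J\subset K$ are disjoint, multiplication extends to a normal map $\cA(I)\,\bar\ot\,\cA(J)\to\cA(K)$.
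\item (Inner covariance) If $f\in\Diff_+(I)$ is the identity near $\partial I$, then $\cA(f)$ is inner.
\item (Vacuum sector) Let $J\subsetneq I$ contain a boundary point $p$ of $I$. The left and right actions of $\cA(J)$ on $L^2(\cA(I))$ extend to an action of $\cA(J\cup_p\bar J)$, where $J\cup_p\bar J$ is the double of $J$ at $p$.
\end{enumerate}
\end{definition}

\subsection{Infinite direct sums}

Let $\cC$ be a unitary tensor category with countably many simple objects. An object of $\Hilb(\cC)$ has the form $Y=\bigoplus_xY_x\ot x$, where the $Y_x$ are separable Hilbert spaces. The von Neumann algebra $\End(Y)$ acts faithfully on $|Y|:=\bigoplus_xY_x$. We call $Y$ \emph{absorbing} if every $Y_x$ is infinite dimensional (compare \cite{HP17}). Any two absorbing objects are unitarily isomorphic.

We use the standard duality maps $\coev_x:1\to x\ot\bar x$, of norm $\sqrt{d_x}$, and write $t^\vee\in\End(\bar Y)$ for the transpose of $t\in\End(Y)$. Equip $\End(Y)$ with the categorical trace. The map $t\mapsto(t\ot1)\coev$ identifies its standard form:
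\begin{equation}\label{eq:L2}
L^2(\End(Y))\cong\Hom(1,Y\ot\bar Y).
\end{equation}
Left and right multiplication by $t$ become $t\ot1$ and $1\ot t^\vee$.

Given isometries $\xi_i:1\to H_i$ indexed by a countable totally ordered set, $\bigotimes_i(H_i,\xi_i)$ denotes the inductive limit of the finite ordered tensor products. Suppose that the index set is $\mathbb N$. Then the algebras $\End(H_1\ot\cdots\ot H_n)$ have weakly dense union in the endomorphisms of the limit. If $\sum\|\xi_n-\xi_n'\|<\infty$, the two limits are canonically isomorphic, compatibly with the actions of these algebras.

\begin{lemma}\label{lem:comm}
Let $\Omega$ be absorbing and let $T:W\ot\Omega\to W'\ot\Omega$. If $T\ot1_\Omega$ commutes with $1\ot\End(\Omega\ot\Omega)$, then $T=T'\ot1_\Omega$ for some $T':W\to W'$. The mirror statement also holds.
\end{lemma}

\begin{proof}
Pick an isometry $v:1\to\Omega$. Then $T\ot1$ commutes with $1\ot(v\ot1)(1\ot v)^*$. So its compressions by $1\ot1\ot v$ and by $1\ot v\ot1$ agree. The first is $T$, and the second has the form $T'\ot1$.
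\end{proof}

Now let $\cC$ be a fusion category, and set $D:=\sum_xd_x^2$. We call an isometry $\epsilon:1\to Q\ot\bar Q$ \emph{regular} if its component on the $x$-isotypic part of $Q$ has squared norm $d_x^2/D$, for every simple $x$. A regular isometry in $\Hilb(Z(\cC))$ is still regular in $\Hilb(\cC)$. Indeed,
\[
\sum_{z}\frac{d_z^2}{D^2}\cdot\frac{[z:x]\,d_x}{d_z}=\frac{d_x^2}{D},
\]
where $z$ runs over the simple objects of $Z(\cC)$, because the central object induced from $x$ has dimension $\sum_z[z:x]\,d_z=Dd_x$.

The next lemma is a form of the well known handle slide property of the regular color.

\begin{lemma}\label{lem:slide}
Let $\epsilon$ be regular, and let $\hat\epsilon:=1_W\ot\epsilon\ot1_{W'}$. For every $\tau$ in a weakly dense subspace of $\End(W\ot W')$, there is $s\in\End(W\ot Q)\,\bar\ot\,\End(\bar Q\ot W')$ such that
\[
s\hat\epsilon=\hat\epsilon\tau\qquad\text{and}\qquad\hat\epsilon^*s=\tau\hat\epsilon^*.
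\]
\end{lemma}

\begin{proof}
By Frobenius reciprocity, it is enough to treat $\tau=(1\ot g)(f\ot1)$, where $y$ is simple, $f:W\to W\ot y$ and $g:y\ot W'\to W'$. Write $\epsilon=D^{-1/2}\sum_a\sqrt{d_a}\,\zeta_a\ot\coev_a$ with unit vectors $\zeta_a\in Q_a\ot\overline{Q_a}$. For simple $a$ and $b$, let $\phi$ run over an orthonormal basis of isometries $b\to y\ot a$, and let $\phi^\sharp:\bar a\to\bar b\ot y$ be the mate of $\phi$. Then
\begin{align*}
\sum_{b,\phi}(\coev_b^*\ot1_y)(\phi^*\ot\phi^\sharp)&=1_y\ot\coev_a^*,\\
\sum_{a,\phi}\frac{d_a}{d_b}\,(\phi^*\ot\phi^\sharp)(1_y\ot\coev_a)&=\coev_b\ot1_y .
\end{align*}
These are the resolutions of the identity of $y\ot a$ and of $\bar y\ot b$, with their legs bent. For the second one, note that the mate $a\to\bar y\ot b$ of $\phi^*$ has squared norm $d_b/d_a$. The two required equations follow by substitution, for
\[
s:=\sum_{a,b,\phi}\sqrt{d_a/d_b}\;|\zeta_b\rangle\langle\zeta_a|\ot\big[(1\ot\phi^*)(f\ot1_a)\big]\ot\big[(1_{\bar b}\ot g)(\phi^\sharp\ot1)\big].\qedhere
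\]
\end{proof}

\subsection{Random Cantor sets}

Fix $0<\alpha<1$. For $x<y$, consider the Poisson process of open intervals $(s,t)\subset(x,y)$ with intensity $\alpha\,ds\,dt/(t-s)^2$. Let $\beta_{x,y}$ be the law of the closed set $R\subset[x,y]$ that is left uncovered. For $f\in\Diff_+(I)$, set
\[
b_f(s,t):=\frac{\sqrt{f'(s)f'(t)}}{f(t)-f(s)}-\frac1{t-s}.
\]
This function on $I\times I$ is bounded in terms of the $C^2$ norm of $f$ and of $\min f'$. We regard square roots of measures as half-densities.

\begin{lemma}\label{lem:cantor}
Under $\beta_{x,y}$, the set $R$ is almost surely a Cantor set containing $x$ and $y$.
\begin{enumerate}[\rm(1)]
\item The family $\beta_{x,y}$ is equivariant under affine maps of $\R$, including reflections. For $f\in\Diff_+(I)$ and $x,y\in I$, the measures $f_*\beta_{x,y}$ and $\beta_{f(x),f(y)}$ are equivalent, and their square roots are at distance at most $\sqrt\alpha\,\|b_f\|_2$.
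\item Let $x<p<y$. Almost surely $p$ lies in a gap $(g,d)$ of $R$, and $(g,d)$ has density
\[
\pi_{x,y}(g,d)=(1-\alpha)\frac{\sin\pi\alpha}{\pi}\Big(\frac{y-x}{(g-x)(y-d)}\Big)^{\alpha}(d-g)^{\alpha-2}
\]
on $x<g<p<d<y$. Given $(g,d)$, the parts of $R$ on the two sides of $p$ are independent, with laws $\beta_{x,g}$ and $\beta_{d,y}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The intensity is invariant under M\"obius transformations of either orientation. Two Poisson processes with equivalent intensities $\lambda,\lambda'$ such that $\delta:=\|\sqrt\lambda-\sqrt{\lambda'}\|<\infty$ have equivalent laws, whose square roots have inner product $e^{-\delta^2/2}$ \cite{Tak90}. These square roots are thus at distance at most $\delta$. Pushing forward to $R$ preserves equivalence and does not increase the distance. This proves (1).

For the rest, M\"obius invariance lets us take $[x,y]=[0,\infty]$. Then $R$ is the closed range of a stable subordinator of index $1-\alpha$ \cite{Man72,FFS85}. The gap containing $p$ has density $(1-\alpha)\frac{\sin\pi\alpha}\pi\,g^{-\alpha}(d-g)^{\alpha-2}$ \cite{Ber99}, which transforms into the stated formula. By the strong Markov property, given $R\cap[0,d]$, the set $R\cap[d,\infty]$ has law $\beta_{d,\infty}$. The symmetry $z\mapsto p^2/z$ gives the conditional law of $R\cap[0,g]$.
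\end{proof}

\subsection{Product systems}

A \emph{product system} in a unitary fusion category $\cD$ assigns an object $H(I)\in\Hilb(\cD)$ to each interval. It comes with associative unitaries $H(I\cup J)\cong H(I)\ot H(J)$ for adjacent intervals $I<J$. A diffeomorphism $f:I\to J$ gives a unitary $H(f):H(I)\to H(J)$ if it is increasing, and $H(f):\overline{H(I)}\to H(J)$ if it is decreasing. These are required to be compatible with composition and with the products.

The algebras $\End(H(I))$ then form a functor on intervals. Inclusions act by $t\mapsto1\ot t\ot1$, and a decreasing diffeomorphism $f$ acts by $t\mapsto H(f)t^\vee H(f)^*$.

Tsirelson \cite{Tsi00} used random Cantor sets of the above kind to build product systems of Hilbert spaces. We add categorical labels to the gaps, and let $\alpha$ tend to zero.

\begin{proposition}\label{prop:ps}
For $0<\alpha<1$, there is a product system $H$ in $\cD$ such that each $H(I)$ is absorbing and $\Diff_+(I)$ acts on it strongly continuously. There is also an object $Q$, a regular isometry $\epsilon:1\to Q\ot\bar Q$ that corresponds under \eqref{eq:L2} to a positive operator $h$, and, for $|I|>2\alpha$, isometries
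\[
\iota_I:\bar Q\ot Q\to H(I)
\]
with absorbing cokernels, such that:
\begin{enumerate}
\item[\rm(P1)] The $\iota_I$ are compatible with translations and reflections.
\item[\rm(P2)] For fixed adjacent $I<J$, we have $\|\iota_{I\cup J}-(\iota_I\ot\iota_J)(1\ot\epsilon\ot1)\|=O(\alpha^{1/3})$ as $\alpha\to0$, uniformly in $\cD$.
\item[\rm(P3)] If $f\in\Diff_+(I)$ is the identity within distance $\alpha$ of $\partial I$, then $\|H(f)\iota_I-\iota_I\|\le\sqrt\alpha\,\|b_f\|_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X$ be the sum of the simple objects of $\cD$, and let $\kappa:1\to X\ot\bar X$ be the regular isometry $D^{-1/2}\sum_x\sqrt{d_x}\,\coev_x$. For a Cantor set $R\subset\R$, define
\[
V(R):=\bar X\ot\Big(\bigotimes_{\text{bounded gaps of }R}(X\ot\bar X,\kappa)\Big)\ot X,\qquad V(\emptyset):=1,
\]
where the gaps are ordered from left to right. If $R$ lies to the left of $R'$, then $R\cup R'$ has one new bounded gap, and $V(R\cup R')=V(R)\ot V(R')$. An increasing diffeomorphism $f$ identifies $V(R)$ with $V(f(R))$. A decreasing one identifies $\overline{V(R)}$ with $V(f(R))$, since $\bar\kappa=\kappa$. Enumerating the gaps by length makes $V$ a Borel field of objects, and all these identifications are Borel.

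Let $m_I:=\delta_\emptyset+\int_{x<y\in I}\beta_{x,y}\,dx\,dy$. By Lemma~\ref{lem:cantor}, the class of $m_I$ is natural under diffeomorphisms, and $m_{I\cup J}$ is equivalent to $m_I\times m_J$. So the spaces of $V$-valued half-densities
\[
H(I):=\int^\oplus V(R)\,dm_I(R)
\]
form a product system. The action of the Polish group $\Diff_+(I)$ on $H(I)$ is Borel, hence strongly continuous. Each $V(R)$ with $R\ne\emptyset$ contains every simple object, so $H(I)$ is absorbing.

Let $Q:=L^2(0,\alpha)\ot X$ and $\epsilon:=r\ot\kappa$, where $r$ is the unit vector
\[
r(s,t):=M^{-1/2}(s+t)^{\alpha/2-1},\qquad M:=\int_0^\alpha\!\!\int_0^\alpha(s+t)^{\alpha-2}\,ds\,dt=\alpha^\alpha\frac{2-2^\alpha}{\alpha(1-\alpha)}.
\]
The kernel $r$ is a positive multiple of $\int_0^\infty\lambda^{-\alpha/2}e^{-\lambda s}e^{-\lambda t}\,d\lambda$, so $h$ is positive.

For $I=[u,v]$, define $\iota_I$ as follows. A function $\phi\in L^2((0,\alpha)^2)$, extended by zero, is sent to $\phi(\min R-u,\,v-\max R)\sqrt{m_I}$. The factor $\bar X\ot X$ is sent into $V(R)$ by inserting $\kappa$ in every bounded gap. This is an isometry, and its cokernel is absorbing because it contains all sections supported on $\min R>u+\alpha$. Properties (P1) and (P3) follow from Lemma~\ref{lem:cantor}(1).

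The two isometries in (P2) both insert $\kappa$ in every bounded gap, and both are decomposable over $(x,y)=(\min R,\max R)$. Let $I\cap J=\{p\}$. By Lemma~\ref{lem:cantor}(2), the norm in (P2) is at most the supremum, over the relevant $(x,y)$, of the distance between the unit vectors $\sqrt{\pi_{x,y}(p-s,p+t)}$ and $r(s,t)$. For $s,t\in(0,\alpha)$,
\[
\frac{\pi_{x,y}(p-s,p+t)}{r(s,t)^2}
=\Big(\frac{\alpha\,(y-x)}{(p-s-x)(y-p-t)}\Big)^\alpha(2-2^\alpha)\frac{\sin\pi\alpha}{\pi\alpha}
=1+O(\alpha|\log\alpha|).
\]
So their inner product is $1-O(\alpha|\log\alpha|)$, and their distance is $O(\alpha^{1/3})$.
\end{proof}

\subsection{The local algebras}

From now on, $\cC=\bigcup\cC_n$ is locally finite. Let $H_n$ be the product system of Proposition~\ref{prop:ps} for $\cD=Z(\cC_n)$ and $\alpha=8^{-n}$. We omit the index $n$ from $Q,\epsilon,h,\iota$. For two sequences, we write $a_n\approx b_n$ if $\|a_n-b_n\|=O(2^{-n})$. Statements involving $\iota_I$ are meant for large $n$. The finitely many remaining choices are arbitrary.

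Define
\[
Y_n(I):=H_1(I)\ot\cdots\ot H_n(I)\in\Hilb(\cC_n),\qquad\cA_n(I):=\End(Y_n(I)).
\]
Half-braidings make $\ot:\cC_{n-1}\boxtimes Z(\cC_n)\to\cC_n$ into a unitary tensor functor, which therefore preserves standard duals. Since $Y_n$ is the image of $Y_{n-1}\boxtimes H_n$, it is a product system by induction. For the same reason, the inclusions $\cA_{n-1}(I)\to\cA_n(I)$, $t\mapsto t\ot1$, commute with all embeddings of intervals. Whenever we reorder tensor factors below, we use these half-braidings.

The image of $1\boxtimes\iota_I$ is, after reordering, an isometry
\[
j_I:\bar Q\ot Y_{n-1}(I)\ot Q\to Y_n(I)
\]
that intertwines the actions of $\cA_{n-1}(I)$. By (P2),
\begin{equation}\label{eq:glue}
j_{I\cup J}\approx(j_I\ot j_J)(1\ot1\ot\epsilon\ot1\ot1).
\end{equation}
Define a normal conditional expectation $e^I_n:\cA_n(I)\to\cA_{n-1}(I)$ by
\[
e_n^I(t):=(\epsilon\ot1\ot\epsilon)^*\,(1_Q\ot j_I^*tj_I\ot1_{\bar Q})\,(\epsilon\ot1\ot\epsilon).
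\]

\begin{lemma}\label{lem:compare}
For every embedding $g:J\to I$, we have $e_n^I\circ\cA_n(g)\approx\cA_{n-1}(g)\circ e_n^J$. If $J\subset\mathring I$ then, uniformly for $t$ in the unit ball of $\cA_n(J)$,
\begin{equation}\label{eq:interior}
j_I^*\,t\,j_I\approx1\ot e_n^J(t)\ot1 .
\end{equation}
\end{lemma}

\begin{proof}
For an inclusion, decompose $I$ into $J$ and at most two other intervals, and apply \eqref{eq:glue}. This gives both statements. For a reflection, the first statement holds exactly, by (P1) and because $\bar\epsilon=\epsilon$. An increasing diffeomorphism extends to a diffeomorphism $f$ of a larger interval $L$ that is the identity near $\partial L$. The statement for $f$ follows from (P3), and we restrict it using the case of inclusions. Every embedding is a composite of these three kinds.
\end{proof}

Let $\mathfrak A(I)$ be the $C^*$-algebraic inductive limit of the $\cA_n(I)$. Composing the $e^I_m$ gives conditional expectations $E_n^I:\mathfrak A(I)\to\cA_n(I)$. The functionals $\psi\circ E_n^I$, with $\psi\in\cA_n(I)_*$, form an increasing union of subspaces of $\mathfrak A(I)^*$. Its norm closure is invariant under left and right multiplication by $\mathfrak A(I)$. It is therefore the predual of a direct summand of $\mathfrak A(I)^{**}$.

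\begin{definition}
We let $\cA(I)$ be that direct summand.
\end{definition}

This von Neumann algebra has separable predual, and the $\cA_n(I)$ are von Neumann subalgebras with weakly dense union.

\begin{lemma}\label{lem:normal}
\begin{enumerate}[\rm(1)]
\item Every embedding $g:J\to I$ induces a normal injective (anti-)homomorphism $\cA(g):\cA(J)\to\cA(I)$.
\item Let $\xi_n:1\to H_n(L)$ be isometries in $\Hilb(Z(\cC_n))$ such that $\xi_n\approx\iota_L\eta_n$ for some isometries $\eta_n:1\to\bar Q\ot Q$. Let $Y_\infty:=\bigotimes_n(H_n(L),\xi_n)\in\Hilb(\cC)$. For $J\subset\mathring L$, the action of $\mathfrak A(J)$ extends to a normal injective homomorphism $\cA(J)\to\End(Y_\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), let $M:=\cA(I)$ and $C_n:=E_n^I$. In case (2), let $M:=\End(Y_\infty)$ and let $C_n:M\to\cA_n(L)$ be the compression. In both cases, the functionals $\psi C_n$ with $\psi$ normal are dense in $M_*$. Let $\gamma:\mathfrak A(J)\to M$ be the map to be extended. Summing the estimates of Lemma~\ref{lem:compare} gives $C_n\gamma\approx\gamma E_n^J$.

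For $m\ge n$, we can write $\psi C_n=\psi_mC_m$ with $\psi_m$ normal and $\|\psi_m\|\le\|\psi\|$. So $\psi C_n\gamma$ is the norm limit of $\psi_m\gamma E_m^J$, and lies in $\cA(J)_*$. Thus $\gamma$ extends normally. Conversely, write $\psi E_n^J=\psi_mE_m^J$, and extend $\psi_m$ along $\gamma$ to a normal functional $\tilde\psi_m$ of the same norm on the range of $C_m$. Then $\psi E_n^J=\lim\tilde\psi_mC_m\gamma$. So $M_*\to\cA(J)_*$ has dense range, and the extension is injective.
\end{proof}

Hence $\cA$ is a functor, and it satisfies locality because each $\cA_n$ does. Given finitely many intervals, we choose $L$ containing them in its interior, and regard their algebras as subalgebras of $\End(Y_\infty)$. Unless stated otherwise, we take $\xi_n:=\iota_L(\bar\theta\ot\theta)$ for some isometry $\theta:1\to Q$.

The next result says that $\cA$ can be cut into blocks inside any prescribed windows.

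\begin{proposition}\label{prop:cut}
Let $K_0<\cdots<K_m$ be disjoint intervals in $\mathring L$. For $1\le i\le j\le m$, let $I^-_{i,j}$ be the interval between $K_{i-1}$ and $K_j$, and let $I^+_{i,j}:=K_{i-1}\cup I^-_{i,j}\cup K_j$. Then there is a unitary
\[
Y_\infty\cong\Omega_0\ot\cdots\ot\Omega_{m+1},
\]
with all $\Omega_i\in\Hilb(\cC)$ absorbing, such that the algebras $F_{i,j}:=\End(\Omega_i\ot\cdots\ot\Omega_j)$ satisfy
\[
\cA(I_{i,j}^-)\subset F_{i,j}\subset\cA(I_{i,j}^+).
\]
\end{proposition}

\begin{proof}
Write $L=M_0\cup K_0\cup M_1\cup\cdots\cup K_m\cup M_{m+1}$. Let $W_n\in\Hilb(Z(\cC_n))$ be absorbing, and choose isometries $a:\bar Q\to W_n$ and $a':Q\to W_n$ with absorbing cokernels. Both $\iota_{K_i}$ and $a\ot a'$ have absorbing cokernel, so some unitary $H_n(K_i)\cong W_n\ot W_n$ carries one to the other. Grouping $H_n(M_i)$ with the adjacent copies of $W_n$, we get
\[
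H_n(L)\cong G_{n,0}\ot\cdots\ot G_{n,m+1}.
\]
By (P2), $\xi_n\approx\xi_{n,0}\ot\cdots\ot\xi_{n,m+1}$ for isometries $\xi_{n,i}:1\to G_{n,i}$ in $\Hilb(Z(\cC_n))$. Explicitly, $\xi_{n,i}=(a'\ot\iota_{M_i}\ot a)(\epsilon\ot\epsilon)$ for $1\le i\le m$, and similarly with $\bar\theta$ and $\theta$ at the two ends.

We may replace $\xi_n$ by this product without changing $Y_\infty$. Reordering the factors then gives the required unitary, with $\Omega_i:=\bigotimes_n(G_{n,i},\xi_{n,i})$. The reordering is compatible with the inductive limits because the $\xi_{n,i}$ commute with half-braidings. The object $\Omega_i$ contains every $G_{n,i}$, and $Z(\cC_n)\to\cC_n$ is dominant, so $\Omega_i$ is absorbing.

Let $F^{(n)}_{i,j}$ be the endomorphism algebra of the product of the $G_{k,l}$ with $k\le n$ and $i\le l\le j$. By construction, $\cA_n(I^-_{i,j})\subset F_{i,j}^{(n)}\subset\cA_n(I^+_{i,j})$. By naturality of the half-braidings, $F^{(n)}_{i,j}$ acts on $Y_\infty$ through its action on $\Omega_i\ot\cdots\ot\Omega_j$. So the union of these algebras is weakly dense in $F_{i,j}$, and the result follows by taking weak closures.
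\end{proof}

\subsection{The axioms}

\begin{theorem}
The functor $\cA$ is a conformal net.
\end{theorem}

\begin{proof}
\emph{Strong additivity.} It is enough to treat adjacent intervals $I<J$. Write $L=L'\cup I\cup J\cup L''$. Let $T$ be an operator on $|Y_\infty|$ that commutes with $\cA(I)$ and $\cA(J)$. Its compression $T_n$ to $|Y_n(L)|$ commutes with $\cA_n(I)$ and $\cA_n(J)$. By \eqref{eq:glue}, the inclusion $Y_{n-1}(L)\to Y_n(L)$ is $\approx V\hat\epsilon$. Here $\hat\epsilon$ inserts $\epsilon$ between $Y_{n-1}(I)$ and $Y_{n-1}(J)$, and
\[
V:Y_{n-1}(L')\ot Y_{n-1}(I)\ot Q\ot\bar Q\ot Y_{n-1}(J)\ot Y_{n-1}(L'')\to Y_n(L)
\]
inserts $\bar\theta$, $\theta$ and the two remaining copies of $\epsilon$, and then applies $j_{L'}\ot j_I\ot j_J\ot j_{L''}$.

For $a\in\End(Y_{n-1}(I)\ot Q)$, we have $Va=j_I(1\ot a)j_I^*\,V$. So $V^*T_nV$ commutes with this algebra, and likewise with $\End(\bar Q\ot Y_{n-1}(J))$. By Lemma~\ref{lem:slide}, applied in $\cC_n$, the operator $\hat\epsilon^*V^*T_nV\hat\epsilon$ commutes with $\cA_{n-1}(I\cup J)$. This operator is $\approx T_{n-1}$, and $T_{n-1}\to T$ weakly. So $T$ commutes with $\cA(I\cup J)$.

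\emph{Factoriality.} Choose windows in Proposition~\ref{prop:cut} with $m=2$ and $I=I^-_{1,1}$. A central element of $\cA(I)$ lies in $F_{1,1}$. By locality and strong additivity, it commutes with $\cA(I^+_{1,2})\supset F_{1,2}$. It is scalar by Lemma~\ref{lem:comm}.

\emph{Split property.} For disjoint $I<J$, choose windows with $I=I^-_{1,1}$ and $J=I^-_{2,2}$. Then restrict the normal homomorphism $F_{1,1}\,\bar\ot\,F_{2,2}\to F_{1,2}$.

\emph{Inner covariance and continuity.} Let $f\in\Diff_+(L)$ be supported in $I\subset\mathring L$. By (P3), $\|H_n(f)\xi_n-\xi_n\|\le8^{-n/2}\|b_f\|_2$ for large $n$. So the unitaries $Y_n(f)\in\cA_n(I)$ converge strongly, together with their adjoints, to a unitary $u(f)\in\cA(I)$. This unitary implements $\cA(f)$ on every $\cA_n$, which proves inner covariance.

The convergence is uniform on sets of such $f$ with $\|b_f\|_2$ bounded, so $f\mapsto u(f)$ is strongly continuous. Up to a reflection, a convergent sequence of embeddings extends to a convergent sequence of diffeomorphisms supported in a fixed $I$. Strong convergence of unitaries implies pointwise norm convergence of the induced maps on preduals. So $\cA$ is continuous.

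\emph{Vacuum sector.} By functoriality, we may take $I=[-1,0]$, $p=0$ and $J\cup_p\bar J=[-r,r]$ with $r<1$. Let $L:=[-1,1]$. The reflection gives $Y_n(L)=Y_n(I)\ot\overline{Y_n(I)}$, so
\[
\mathcal H_n:=\Hom(1,Y_n(L))=L^2(\cA_n(I))
\]
by \eqref{eq:L2}. The right action of $t\in\cA_n(I)$ is the action of its reflection in $\cA_n([0,1])$.

Let $\eta_n:1\to\bar Q\ot Q$ be the vector corresponding to $h^\vee$, and set
\[
\xi_n:=(\iota_{[-1,0]}\ot\iota_{[0,1]})(1\ot\epsilon\ot1)\eta_n\approx\iota_L\eta_n .
\]
For this choice, $\mathcal H:=\Hom(1,Y_\infty)$ is the inductive limit of the $\mathcal H_n$. It carries a normal action of $\cA([-r,r])$ by Lemma~\ref{lem:normal}(2). It remains to show that $\mathcal H$ is the standard form of $\cA(I)$, with the same left and right actions of the $\cA_n(I)$.

By naturality of the half-braidings, the inclusion $\mathcal H_{n-1}\to\mathcal H_n$ is
\[
w_n(\zeta)=j_I\,(h^\vee\ot\zeta\ot h)\,j_I^* .
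\]
It satisfies $w_n^*tw_n=e_n^I(t)$ for $t\in\cA_n(I)$. So the left action on $\mathcal H$ extends to a normal representation of the factor $M:=\cA(I)$. Since $h$ is positive, $w_n$ commutes with the modular conjugations, and both $w_n$ and $w_n^*$ preserve the positive cones. So $\mathcal H$ inherits a conjugation $\mathcal J$ and a self-dual cone, which is fixed by $\mathcal J$ and preserved by $t\mathcal Jt\mathcal J$ for $t\in M$.

Clearly $\mathcal JM\mathcal J\subset M'$. Conversely, let $T\in M'$. Its compression to $\mathcal H_n$ is the restriction of $\mathcal Jt_n\mathcal J$, for some $t_n\in\cA_n(I)$ with $\|t_n\|\le\|T\|$. Then $\mathcal Jt_n\mathcal J\to T$ weakly. So $M'=\mathcal JM\mathcal J$, and $\mathcal H$ is the standard form of $M$ by \cite{Haa75}.
\end{proof}

\section{Representations}

This section contains the proofs of Theorems~\ref{thmC} and~\ref{thmA}. For spin chains built from a fusion category, the analogous computation of the dualizable sectors is due to C.~Jones \cite{Jon24}; see \cite{BJ26} for chains with infinite multiplicities.

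\subsection{Localized endomorphisms}

A representation of $\cA$ is a compatible family of normal actions of the algebras $\cA(I)$, $I\subset S^1$. We write $I'$ for the closure of $S^1\setminus I$. The vacuum representation satisfies Haag duality, $\cA(I')=\cA(I)'$ \cite{BDH15}.

The local algebras are infinite factors. So every non-zero representation is isomorphic to one that is \emph{localized} in a prescribed interval $O$, meaning that it agrees with the vacuum representation on $\cA(O')$. Such a representation restricts to an endomorphism of $\cA(I)$ for every $I\supset O$, and intertwiners between two of them lie in $\cA(O)$. We use the usual description of the braided tensor structure in these terms, as in \cite[\S3]{Hen17}. The tensor product is composition. If $\Ad(V)\rho_1$ is localized to the right of $\rho_2$, the braiding $\rho_1\rho_2\to\rho_2\rho_1$ is $\rho_2(V)^*V$.

Regard $L$ as an interval in $S^1$, and apply Proposition~\ref{prop:cut} with eight windows. Shift the indices so that the inner blocks are $\Omega_{-3},\dots,\Omega_3$, and identify each of them with a fixed absorbing object $\Omega$. Set
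\[
F:=F_{-3,3},\qquad N:=I^-_{-3,3},\qquad O:=I^+_{0,0}.
\]
Then $F_{0,0}\subset\cA(O)\subset F_{-1,1}\subset F_{-2,2}\subset\cA(N)\subset F$.

\subsection{From central objects to representations}

Let $(w,c)$ be a non-zero object of $Z(\Hilb(\cC))$, with half-braiding $c_y:w\ot y\to y\ot w$. Choose a unitary $u:w\ot\Omega\to\Omega$. Let
\[
U:w\ot\Omega_{-3}\ot\cdots\ot\Omega_3\to\Omega_{-3}\ot\cdots\ot\Omega_3
\]
be the unitary that moves $w$ past the first three blocks using $c$, and then absorbs it into $\Omega_0$ using $u$. Define an endomorphism of $F$ by
\[
\rho_w(t):=U(1_w\ot t)U^* .
\]
By naturality of $c$, it is the identity on $F_{-3,-1}$ and on $F_{1,3}$, and it preserves $F_{i,j}$ for $i\le0\le j$.

Let $\cA(N)$ act on the vacuum Hilbert space by $\rho_w$, and let $\cA(O')$ act as usual. The two actions agree on both components of $N\cap O'$. We claim that if $J_1\subset N$ and $J_2\subset O'$ have disjoint interiors, then the actions of $\cA(J_1)$ and $\cA(J_2)$ commute. This is clear if $J_1\subset O'$ or $J_2\subset N$. By strong additivity, it only remains to treat $J_1\subset O$ and $J_2\subset N'$. In that case $\rho_w(\cA(J_1))\subset F_{-1,1}\subset\cA(N)$, which proves the claim.

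Actions of the intervals in a cover of $S^1$ that satisfy these two conditions extend uniquely to a representation \cite[Lem.~1.9]{BDH15}. So $\rho_w$ defines a representation localized in $O$.

\begin{proposition}\label{prop:ff}
The assignment $w\mapsto\rho_w$ is a fully faithful unitary braided tensor functor $Z(\Hilb(\cC))\to\Rep(\cA)$.
\end{proposition}

\begin{proof}
Let $(w',c',u',U')$ be a second set of data. A morphism $\phi:w\to w'$ of central objects gives an intertwiner $u'(\phi\ot1)u^*\in F_{0,0}$. This defines a faithful $*$-functor.

Conversely, let $T\in\cA(O)\subset F_{-1,1}$ be an intertwiner. It commutes with $F_{-2,-1}$ and $F_{1,2}$, so $T\in F_{0,0}$ by Lemma~\ref{lem:comm}. Since $T$ intertwines the two actions of $F_{0,1}$, the same lemma gives $u'^*Tu=\phi\ot1$ for some $\phi:w\to w'$. Since $T$ intertwines the two actions of $F_{-1,0}$, it gives $c_\Omega'^*(1\ot\phi)c_\Omega=\phi'\ot1$ for some $\phi'$. Restricting to a copy of $1\subset\Omega$ shows that $\phi'=\phi$. So $\phi$ commutes with the half-braidings, and the functor is full.

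The unitary $U(1\ot U')$ is the one associated to the central object $w\ot w'$ and to the choice $u(1\ot u')$. Hence $\rho_w\rho_{w'}=\rho_{w\ot w'}$, compatibly with associativity and with morphisms.

Finally, define $\hat U$ like $U$, but absorbing $w$ into $\Omega_2$. Let $V:=\hat UU^*\in F_{0,2}$. Then $\Ad(V)\rho_w$ is localized in $I^+_{2,2}$, which lies to the right of $O$. By naturality of $c$,
\[
\hat U(1\ot U')=U'(1\ot\hat U)(c_{w'}\ot1).
\]
Therefore
\[
\rho_{w'}(V)^*V\cdot U(1\ot U')=U'(1\ot U\hat U^*)U'^*\,\hat U(1\ot U')=U'(1\ot U)\,(c_{w'}\ot1).
\]
So the braiding of $\rho_w$ and $\rho_{w'}$ is the image of $c_{w'}$.
\end{proof}

\subsection{From representations to central objects}

\begin{proposition}\label{prop:surj}
Every representation $\rho$ localized in $I^-_{0,0}$ is equal to $\rho_w$ for some $(w,c)$ and some $u$.
\end{proposition}

\begin{proof}
The endomorphism $\rho$ is the identity on $F_{-3,-1}$ and on $F_{1,3}$. Let $-1\le i\le0\le j\le1$. Then $\rho(F_{i,j})\subset\cA(I^+_{i,j})\subset F_{i-1,j+1}$, and $\rho(F_{i,j})$ commutes with $F_{i-2,i-1}$ and $F_{j+1,j+2}$. So $\rho(F_{i,j})\subset F_{i,j}$ by Lemma~\ref{lem:comm}.

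Fix an isometry $v:1\to\Omega$, and let $p_i\in F_{i,i}$ be the projection $vv^*$. For $t\in\End(\Omega\ot\Omega)$, write $t_i$ for its copy in $F_{i,i+1}$. Let $s:=(1\ot v)(v^*\ot1)$. Then $s_i$ is a partial isometry from $p_i$ to $p_{i+1}$, and
\begin{equation}\label{eq:shift}
t_i\,s_{i+1}s_i=s_{i+1}s_i\,t_{i+1}.
\end{equation}

Let $k:w\to\Omega$ be an isometry onto the range of $\rho(p_0)$. Then $\rho(s_0)$ is a partial isometry from $\rho(p_0)$ to $p_1$, and $\rho(s_{-1})$ is a partial isometry from $p_{-1}$ to $\rho(p_0)$. So
\[
\rho(s_0)=(1\ot v)\,u\,(k^*\ot1),\qquad\rho(s_{-1})=(1\ot k)\,\tilde u^*\,(v^*\ot1)
\]
for some unitaries $u:w\ot\Omega\to\Omega$ and $\tilde u:\Omega\ot w\to\Omega$. Applying $\rho$ to \eqref{eq:shift} for $i=0$ and $i=-2$ gives
\begin{equation}\label{eq:rho}
\rho(t_0)=(u\ot1)(1_w\ot t)(u\ot1)^*,\qquad
\rho(t_{-1})=(1\ot\tilde u)(t\ot1_w)(1\ot\tilde u)^*.
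\end{equation}

Set $c_\Omega:=\tilde u^*u$. The two formulas \eqref{eq:rho} agree on $F_{0,0}$, so $c_\Omega$ is natural with respect to $\End(\Omega)$. Every object is a summand of $\Omega$, so $c_\Omega$ extends uniquely to a natural unitary $c_y:w\ot y\to y\ot w$. Applying $\rho$ to $s_ip_ip_{i+1}=p_ip_{i+1}$ for $i=0,-1$ gives $u(1\ot v)=k=\tilde u(v\ot1)$. Hence $c_1=1_w$.

Applying $\rho$ to \eqref{eq:shift} for $i=-1$ gives
\[
\rho(t_{-1})\,(1\ot u)(\tilde u^*\ot1)=(1\ot u)(\tilde u^*\ot1)\,\rho(t_0),
\]
where both sides are read in $\End(\Omega\ot\Omega)$. By \eqref{eq:rho}, this says that $(1\ot c_\Omega)(c_\Omega\ot1)$ is natural with respect to $\End(\Omega\ot\Omega)$. So there is a natural unitary $c'$ with $c'_{x\ot y}=(1\ot c_y)(c_x\ot1)$ for all $x$ and $y$. Taking $y=1$ shows that $c'=c$. Thus $c$ is a unitary half-braiding.

By \eqref{eq:rho}, $\rho$ and $\rho_w$ agree on $F_{-1,0}$ and on $F_{0,1}$. So they agree on the algebras of $I^-_{-1,0}$, $I^-_{0,1}$ and $O'$. These three intervals cover the circle, and $\rho=\rho_w$ by strong additivity.
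\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
The braided tensor functor of Proposition~\ref{prop:ff} is fully faithful. It is essentially surjective by Proposition~\ref{prop:surj}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Take $\cC$ from Theorem~\ref{thmB} and $\cA$ from Theorem~\ref{thmC}. A dualizable object of $Z(\Hilb(\cC))$ has an underlying object that is dualizable in $\Hilb(\cC)$, and therefore lies in $\cC$. Conversely, every object of the fusion category $Z(\cC)$ is dualizable. Hence
\[
\Rep^{\mathrm d}(\cA)\cong Z(\cC)\cong\cB\boxtimes\cS .\qedhere
\]
\end{proof}

\end{document}
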